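\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\N}{\mathcal N}
\newcommand{\tG}{\tilde G}
\newcommand{\tM}{\tilde M}
\newcommand{\bG}{{\bf G}'}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\trans}{\operatorname{transfer}}
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Stabilisation of the twisted trace formula and\\ infinitesimal characters at the finite places}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
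\maketitle

\section{Introduction}

Our aim is to split the spectral stabilisation of the twisted trace formula into identities between representations of finite length.

Let $k$ be a number field, $\tG$ a twisted space under a connected reductive $k$-group $G$, and $\omega$ a unitary automorphic character of $G$. Fix a finite set of places $V$ containing the set $V_{ram}$ of \cite[VI.1.1]{MW}, an archimedean infinitesimal character $\nu_\infty$, and a system $c^V$ of Satake parameters outside $V$. The main theorem of Moeglin and Waldspurger \cite[8.1]{X}, which extends that of Arthur \cite{A2}, is the identity
$$
\pi_{disc}(\nu_\infty,c^V)=\sum_{\bG}i(\tG,\bG)\sum_{\nu'_\infty\mapsto\nu_\infty,\ c'^V\mapsto c^V}\trans\,\pi^{\bG}_{st}(\nu'_\infty,c'^V).\eqno(1)
$$
Its proof assumed two forms of the fundamental lemma. The one for spherical Hecke algebras is in \cite{LMW}, and the weighted one has recently been proved by Halleck-Dub\'e \cite{HD}.

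No parameter in (1) separates representations at the finite places of $V$. Its terms are therefore a priori infinite sums, with unbounded ramification. Finite length is known for general linear and classical groups, and is left as a question in \cite[8.4]{X}.

We construct the missing parameter. Let $F$ be a $p$-adic field, with $p$ arbitrary, and let $T$ and $W$ be the abstract Cartan and the Weyl group of $G$. To every irreducible representation $\pi$ of $G(F)$ we attach an \emph{infinitesimal character}
$$
\nu_R(\pi)\in W\backslash\bigl(X^*(T)\otimes\overline F\bigr)/\{\text{ball of radius }R\}.
$$
The radius $R$ is large but does not depend on $\pi$. For a torus, $\nu_R(\pi)$ is the differential of the character $\pi$, and this case already shows that some ball must be divided out. Each fibre of $\nu_R$ is a finite union of Bernstein components, so a value $b$ defines an idempotent $e_b$ of the Bernstein centre. The local result (Theorem \ref{local}) is that these idempotents preserve stability and commute with twisted endoscopic transfer:
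$$
(e_bf)^{\bG}=\sum_{b'\mapsto b}e_{b'}\,f^{\bG}.\eqno(2)
$$
Now let $\nu_V$ denote a choice of infinitesimal character at \emph{every} place of $V$. The global result (Theorem \ref{global}) is, for all $\tG$ and $\omega$,
$$
\pi_{disc}(\nu_V,c^V)=\sum_{\bG}i(\tG,\bG)\sum_{\nu'_V\mapsto\nu_V,\ c'^V\mapsto c^V}\trans\,\pi^{\bG}_{st}(\nu'_V,c'^V).\eqno(3)
$$
Here every term has finite length, the representations $\pi^{\bG}_{st}(\nu'_V,c'^V)$ are stable, and the sum is finite. Summing (3) over the components of $\nu_V$ at the finite places gives back (1).

The passage from (2) to (3) is short, and the work lies in (2). The idea is that near a semisimple element, $e_b$ acts on test functions as a Fourier multiplier on the Lie algebra of the centraliser. Such multipliers commute with transfer, by theorems of Waldspurger and Ng\^o. The difficulty is to obtain this description on a neighbourhood that does not shrink when $b$ grows, without any hypothesis on $p$. We use two tools. Proposition \ref{key} shows that, up to conjugation, a function with bounded support needs only frequencies lying at bounded distance from a Cartan subspace. Lemma \ref{conj} turns convolution on the twisted space into convolution on the Lie algebra of a centraliser. Since the elliptic set is compact modulo the centre, finitely many neighbourhoods then suffice, and the theory of elliptic representations gives the rest.

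Several of these ideas have a history. The contraction of nilpotent frequencies in \ref{nilp} is a variant of Howe's proof of his finiteness theorem \cite{Ho1,HC}, and the idempotents of \ref{cells} come from his Kirillov theory \cite{Ho2}. The untwisted case of Lemma \ref{conj} is a weak form of the Kashiwara--Vergne equation, used for the orbit method in \cite{BS}. The reduction to elliptic representations is Arthur's \cite{A1}, and is also the method of \cite{LMW}.

The closest earlier result is that of Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}. They describe the depth-$r$ projector by a Fourier transform and deduce its stability when $p$ is good. Invariants playing the role of the leading term of $\nu_R(\pi)$ occur in \cite{KM,BC}, and the stability of the corresponding central elements is studied in \cite{BL}. Hansen \cite{Han} proves that the Fargues--Scholze centre preserves stability. Compatibility of the stable centre with twisted transfer is a conjecture of Haines \cite{Hai}, with special cases in \cite{LM,Li}. For classical groups and large $p$, depth is compared across twisted transfer in \cite{GV,O}. Formula (2) is a statement of the kind Haines predicts, for a family of idempotents whose sum is $1$, and it holds for every twisted space and every $p$.

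We do not settle the question of \cite[8.4]{X}. It is equivalent to the assertion that $c^V$ allows only finitely many $\nu_V$; see \ref{finite}.

\section{General notation}\label{notation}

Except in Section \ref{stab}, $F$ is a finite extension of $\mathbb Q_p$. We fix a uniformiser $\varpi$, with $|\varpi|=q^{-1}$, and a non-trivial character $\psi$ of $F$. Gothic letters denote $F$-points of Lie algebras. A lattice is a compact open $\mathcal O_F$-submodule, and norms are sup norms. The Fourier transform $\hat\varphi(Y)=\int\varphi(X)\psi(\langle Y,X\rangle)\,dX$ is a function on the dual space. For a lattice $\Lambda$, with annihilator $\Lambda^\perp$, put
$$
\varphi_{Y,\Lambda}(X)=1_\Lambda(X)\psi(-\langle Y,X\rangle),\qquad\text{so that}\qquad \hat\varphi_{Y,\Lambda}=\vol(\Lambda)1_{Y+\Lambda^\perp}.
$$

Let $H$ be a connected reductive group, with abstract Cartan $T$ and Weyl group $W$. Give $X^*(T)\otimes\overline F$ the sup norm $\|\cdot\|$ of a basis of $X^*(T)$, and give its quotient by $W$ the induced ultrametric distance $d$. Write $\nu$ for the Chevalley map from $\h^*$ to this quotient. Let $\N_R(H)$ be the set of classes for the equivalence relation $d\le R$, and let $\nu_R:\h^*\to\N_R(H)$ be the induced map. It is invariant and locally constant.

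There are natural maps with finite fibres $\N_R(M)\to\N_R(G)$ for a Levi subgroup $M$, and $\N_R(G')\to\N_R(G)$ for a twisted endoscopic group $G'$. The second comes from $X^*(T')=X^*(T)^\theta$. We write $b'\mapsto b$ for either of them. If $G'_1$ is an extension of $G'$ by a central torus, then $\N_R(G')\subset\N_R(G'_1)$.

Let $\h(r)$ be the set of $X\in\h$ whose semisimple part has norm at most $r$ in $X_*(T)\otimes\overline F$. It is open, closed and invariant, and it contains a lattice. Some lattice meets every $H_{SC}(F)$-orbit in $\h(r)$: conjugate the semisimple part into one of finitely many Cartan subalgebras, then contract the nilpotent part. For small $r$ the exponential identifies $\h(r)$ with an open subset of $H(F)$, compatibly with conjugation and Haar measures. We transport functions by it without comment.

Two functions in $C_c^\infty(\h)$ are \emph{equivalent}, written $\equiv$, if they have the same image in the space $I(\h)$ of $H_{SC}(F)$-coinvariants. The same definition applies on $\h^*$. The Fourier transform preserves $\equiv$, and so does multiplication by an invariant locally constant function.

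For twisted spaces we follow \cite[Chapter I]{MW}. In particular $\theta$ has finite order on the centre of $G$, and $\omega$ is unitary and trivial on the image of $G_{SC}(F)$. We call an $\omega$-representation $\tilde\pi$ irreducible when the underlying representation $\pi$ of $G(F)$ is irreducible. Virtual representations are identified with their characters. The space $I(\tG)$ is the quotient of $C_c^\infty(\tG(F))$ by the functions whose strongly regular $\omega$-orbital integrals vanish. These are exactly the functions annihilated by all characters \cite[5.5]{W3}.

An endoscopic datum $\bG$ is always relevant and comes with fixed auxiliary data $G'_1,\tG'_1,C_1,\lambda_1$, with $\lambda_1$ unitary. Functions and representations ``on $\bG$'' are those on $\tG'_1(F)$ with the prescribed behaviour under $C_1(F)$. A function is \emph{unstable} if its stable orbital integrals vanish.

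\section{Almost semisimple frequencies}

A Cartan subspace of $\h^*$ is the space of fixed points of a maximal $F$-torus. Fix representatives $\ft_1^*,\dots,\ft_l^*$ of their $H_{SC}(F)$-conjugacy classes. A subset of $\h^*$ is \emph{almost semisimple} if it lies at bounded distance from $\ft_1^*\cup\dots\cup\ft_l^*$.

\subsection{Perturbation of a semisimple element}

\begin{lem}\label{lip}
Let $\ft^*$ be a Cartan subspace of $\h^*$. There is $C$ such that $d(\nu(S+E),\nu(S))\le C|E|$ for all $S\in\ft^*$ and $E\in\h^*$.
\end{lem}
Extend scalars to $\overline F$ and identify $\h^*$ with $\h$ by an invariant form. The functions $\tr d\rho(X)^j$, for $\rho$ an algebraic representation, span the invariant polynomials. So we may fix finitely many $\rho$ such that two elements of $\ft$ with the same multiset of eigenvalues in each $\rho$ are $W$-conjugate.

In a basis of weight vectors, $d\rho(S)$ is diagonal and the entries of $d\rho(E)$ are bounded by $r=C_1|E|$. Expand $\det(z-d\rho(S+E))$ in these entries. For the Gauss norm of any disc of radius $r'>r$, each diagonal entry of $z-d\rho(S)$ has norm at least $r'$. Hence the term $\det(z-d\rho(S))$ strictly dominates all the others, and the two characteristic polynomials have the same number of roots in every such closed disc.

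Let $S'\in\ft$ be conjugate to the semisimple part of $S+E$. By the above, there is a family $\sigma$ of permutations of the weights of the $\rho$, counted with multiplicity, such that
$$
\ell_\sigma(S,S')=\bigl(\mu(S')-(\sigma\mu)(S)\bigr)_{\rho,\mu}
$$
has norm at most $r$. Thus $(S,S')$ is within $C_2r$ of the kernel of the linear map $\ell_\sigma$. This kernel is contained in the union of the graphs of the elements of $W$, hence in one of them. There are only finitely many $\sigma$, and the lemma follows.\fin

In particular, if $\Sigma$ is almost semisimple and $\Gamma$ is a lattice, then for $R$ large $\nu_R$ is constant on $Y+\Gamma$ for every $Y\in\Sigma$.

\subsection{Reduction to almost semisimple frequencies}\label{reduction}

\begin{prop}\label{key}
For every lattice $\Gamma\subset\h^*$ there are a lattice $\Gamma'$ and an almost semisimple set $\Sigma$ such that every $\Gamma$-invariant $\Phi\in C_c^\infty(\h^*)$ is equivalent to a $\Gamma'$-invariant function supported in $\Sigma$.
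\end{prop}
The proof is independent of what follows and is given in Section \ref{proofkey}.

\begin{cor}\label{packets}
For every lattice $\Lambda\subset\h$ there are $r'>0$ and an almost semisimple set $\Sigma$ such that every $\varphi\in C_c^\infty(\h(r'))$ is equivalent to a linear combination of the $\varphi_{Y,\Lambda}$ with $Y\in\Sigma$.
\end{cor}
Let $\Lambda_0$ be a lattice meeting every orbit in $\h(1)$. By a partition of unity, a function supported in $\h(1)$ is equivalent to one supported in $\Lambda_0$. By the proposition with $\Gamma=\Lambda_0^\perp$, it is then equivalent to a function supported in a fixed lattice $\Lambda_1$, with Fourier transform supported in a fixed almost semisimple set. Choose $n$ with $\varpi^n\Lambda_1\subset\Lambda$ and rescale by $\varpi^n$. It remains to note that a function supported in $\Lambda$ is a combination of the $\varphi_{Y,\Lambda}$, with $Y$ in the support of its Fourier transform.\fin

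\section{The infinitesimal character of a $p$-adic representation}

\subsection{A conjugation formula}\label{formula}

Let $\eta\in\tG(F)$ be semisimple, with connected centraliser $G_\eta$. In this section put $\h=\g_\eta$ and $\q=(1-\Ad\eta)\g$, and let $\mathrm p:\g\to\h$ be the projection along $\q$. It identifies $\h^*$ with a subspace of $\g^*$.

\begin{lem}\label{conj}
There are analytic maps $A,B$ from a neighbourhood of $0$ in $\g\times\h$ to $\g$, vanishing at $0$, such that, with $A=A(Z,X)$ and $B=B(Z,X)$,
$$
\exp(e^{\ad A}Z)\exp(X)\,\eta=\exp(B)\exp(X+\mathrm pZ)\,\eta\,\exp(-B).
$$
\end{lem}
Over a complete valued field of characteristic zero, a system of analytic equations which has a formal solution without constant term has a convergent one without constant term \cite[Theorem 1.2]{Ar}. So a formal solution is enough.

Let $F'/F$ be a finite Galois extension containing the eigenvalues of $\vartheta=\Ad\eta$. We work in the completed free Lie algebra over $F'$ on $X$ and on generators $Z_a$, where $a$ runs over these eigenvalues and $1$. Let $\vartheta$ act on it by fixing $X$ and multiplying $Z_a$ by $a$. Let the Galois group act semilinearly, permuting the $Z_a$. With $Z=\sum Z_a$, we seek Galois-invariant series $A,B$ for which
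$$
\mathcal E=\log\bigl(\exp(e^{\ad A}Z)\exp X\bigr)-\log\bigl(\exp B\,\exp(X+Z_1)\exp(-\vartheta B)\bigr)
$$
vanishes. The choice $A=0$, $B=\sum_{a\ne1}(1-a)^{-1}Z_a$ makes $\mathcal E$ vanish in degree $1$.

Suppose that $\mathcal E$ begins with a term $\mathcal E_n$ of degree $n\ge2$. Replace $A$ by $A+A'$ and $\exp B$ by $\exp B''\exp B\exp B'$. Here $A'$ and $B'$ have degree $n-1$, $B''$ has degree $n$, and $\vartheta B'=B'$. Lower degrees are unaffected, and $\mathcal E_n$ becomes
$$
\mathcal E_n+[A',Z]-[B',X+Z_1]-(1-\vartheta)B''.\eqno(1)
$$
The $\vartheta$-fixed component of $\mathcal E_n$ can be written $[P,X]+\sum_a[P_a,Z_a]$, with $\vartheta P=P$ and $\vartheta P_a=a^{-1}P_a$. Taking $B'=P$ and $A'=P-\sum_aP_a$ cancels the $\vartheta$-fixed component of (1). A suitable $B''$ cancels the other components. Since (1) is affine in the unknowns, we may average the solution over the Galois group. This completes the induction on $n$.\fin

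Consider a compact open subgroup $K\subset G(F)$ on which $\omega$ is trivial, and a $K$-stable lattice $L$ in the domain of the exponential. The pair $(K,L)$ is \emph{adapted to $\eta$} if:
\begin{itemize}
\item $L=(L\cap\h)\oplus(L\cap\q)$, and $\exp(\varpi^nL)$ is a subgroup of $K$ for all $n\ge0$;
\item $A$ and $B$ converge on $L\times(L\cap\h)$, and $\exp A,\exp B$ take values in $K$ there;
\item for $X\in L\cap\h$, the map $Z\mapsto e^{\ad A(Z,X)}Z$ is a measure-preserving bijection of $L$.
\end{itemize}
It is \emph{small} if it is adapted to the element $1$ of the untwisted group $G$.

There are small pairs adapted to $\eta$, with $L$ as small as we like. Take a lattice $L_0$ split by $\h\oplus\q$, a small $K$ stabilising it, and $L=\varpi^nL_0$ with $n$ large. The map in the last condition is the identity plus terms of degree at least $2$ in $(Z,X)$, so it is an isometry of $L$ onto itself.

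Let $(K,L)$ be adapted to $\eta$. Let $e$ on $L$ and $u$ on $\tG(F)$ be locally constant functions invariant under $K$-conjugation. The change of variable $Z\mapsto e^{\ad A}Z$ gives, for $X\in L\cap\h$,
$$
\int_Le(Z)\,u(\exp(Z)\exp(X)\eta)\,dZ=\int_Le(Z)\,u(\exp(X+\mathrm pZ)\eta)\,dZ.\eqno(2)
$$

\subsection{Cells and their idempotents}\label{cells}

Let $(K,L)$ be small. A \emph{cell} is a subset $\Omega_Y=\Ad^*(K)Y+L^\perp$ of $\g^*$. For a cell $\Omega$, let $e_\Omega$ be the function on $L$ with $\hat e_\Omega=1_\Omega$.

By \ref{formula}(2) with $\eta=1$, two $K$-invariant functions on $L$ have the same convolution in the group as in the Lie algebra. So the $e_\Omega$ are orthogonal self-adjoint idempotents of the Hecke algebra, and they commute with $K$. The sum of those with $\Omega\subset(\varpi^nL)^\perp$ is the Haar probability measure of $\exp(\varpi^nL)$. Hence $\sum_\Omega\pi(e_\Omega)=1$ in any smooth representation, the sum being finite on each vector.

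We say that $\Omega$ \emph{occurs} in $\pi$ if $\pi(e_\Omega)\ne0$. Averaging over $K$ shows that for admissible $\pi$
$$
\tr\pi(\varphi_{Y,L})\ge0,\quad\text{with strict inequality if and only if $\Omega_Y$ occurs in $\pi$.}\eqno(1)
$$

\begin{lem}\label{inter}
Let $\Omega$ and $\Omega'$ be cells, possibly for different small pairs, which occur in the same irreducible representation $\pi$. Then $\Ad^*(g)\Omega$ meets $\Omega'$ for some $g\in G(F)$.
\end{lem}
By irreducibility there is $g$ with $\pi(e_{\Omega'})\pi(g)\pi(e_\Omega)\ne0$. Let $e$ be the conjugate of $e_\Omega$ by $g$. Then $e_{\Omega'}*e\ne0$. Both factors are self-adjoint idempotents, so
$$
0<\|e_{\Omega'}*e\|_2^2=\int_{G(F)}e_{\Omega'}\,\overline e.
$$
Transfer this integral to $\g$. By the Plancherel formula it is the volume of $\Omega'\cap\Ad^*(g)\Omega$.\fin

\subsection{Definition and first properties}\label{definition}

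\begin{prop}\label{def}
There is $R_0$ with the following property. For $R\ge R_0$ and every irreducible smooth representation $\pi$ of $G(F)$, there is a unique $\nu_R(\pi)\in\N_R(G)$ such that every cell occurring in $\pi$, for any small pair, contains a point $Y$ with $\nu_R(Y)=\nu_R(\pi)$.
\end{prop}
Fix a small pair and apply Corollary \ref{packets} to $L$, obtaining $r'$ and $\Sigma$. The character of $\pi$ does not vanish on $\g(r')$, because $\pi$ has vectors fixed by small open subgroups. By \ref{cells}(1), we conclude:
$$
\text{for every irreducible $\pi$, some cell $\Omega_Y$ with $Y\in\Sigma$ occurs in $\pi$.}\eqno(1)
$$
By Lemma \ref{lip} there is $R_0$ such that, for $R\ge R_0$, the map $\nu_R$ is constant on each of these cells. The only possible value of $\nu_R(\pi)$ is then $\nu_R(Y)$, and it has the required property by Lemma \ref{inter}.\fin

Fix a small pair. The \emph{level} $n(\pi)$ is the least $n\ge0$ such that $\pi$ has a non-zero vector fixed by $\exp(\varpi^nL)$.

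\begin{lem}\label{level}
(i) For fixed $R\ge R_0$, the difference $n(\pi)-\log_q\max(R,\|\nu_R(\pi)\|)$ is bounded independently of $\pi$.

(ii) Let $C\subset G$ be a central torus and $\lambda$ a character of $C(F)$. For $R$ large, every irreducible $\pi$ on which $C(F)$ acts by $\lambda$ has $\nu_R(\pi)\in\N_R(G/C)$.
\end{lem}
Take $Y$ as in (1). As $\Sigma$ is almost semisimple, $|Y|\le C_1\max(R,\|\nu_R(\pi)\|)$. This bounds $n(\pi)$ from above. Conversely, some cell contained in $(\varpi^{n(\pi)}L)^\perp$ occurs in $\pi$. By Proposition \ref{def} this gives $\|\nu_R(\pi)\|\le\max(R,C_2q^{n(\pi)})$, which proves (i).

For $X\in\mathfrak c\cap L$ we have $\pi(\exp X)\pi(e_{\Omega_Y})=\psi(\langle Y,X\rangle)\pi(e_{\Omega_Y})$. So the restriction of $Y$ to $\mathfrak c$ is bounded in terms of $\lambda$. This restriction is the image of $\nu(Y)$ under the map induced by $X^*(T)\to X^*(C)$. That homomorphism of lattices is split surjective with kernel $X^*(T/C)$, which proves (ii).\fin

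\subsection{Descent to the centraliser of a semisimple element}\label{descent}

Return to $\eta$ and $\h=\g_\eta$. For $r$ small and $\varphi\in C_c^\infty(\h(r))$, let $f_{\eta,\varphi}$ be the image of the measure $dk\otimes\varphi(X)dX$ under
$$
(k,X)\mapsto k^{-1}\exp(X)\eta k.
$$
Here $dk$ is the Haar probability measure of a compact open subgroup $K$ on which $\omega$ is trivial. The map is a submersion, so we may regard $f_{\eta,\varphi}$ as an element of $C_c^\infty(\tG(F))$. Its class in $I(\tG)$ is independent of $K$ and depends only on the class of $\varphi$ in $I(\h)$.

For $b\in\N_R(G)$, define an operator $E_b$ on $C_c^\infty(\h)$ by
$$
\widehat{E_b\varphi}(Y)=\begin{cases}\hat\varphi(Y)&\text{if }\nu_R(Y)=b,\\0&\text{otherwise,}\end{cases}
$$
where $\nu_R(Y)$ is computed in $\g^*$. It preserves equivalence.

\begin{prop}\label{desc}
For every small $r>0$ there are $r'\in(0,r]$ and $R_\eta$ with the following property. Let $R\ge R_\eta$, $b\in\N_R(G)$ and $\varphi\in C_c^\infty(\h(r'))$. Then $E_b\varphi$ is equivalent to a function $\varphi^b\in C_c^\infty(\h(r))$, and for every irreducible $\tilde\pi$
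$$
\tr\tilde\pi(f_{\eta,\varphi^b})=\begin{cases}\tr\tilde\pi(f_{\eta,\varphi})&\text{if }\nu_R(\pi)=b,\\0&\text{otherwise.}\end{cases}
$$
\end{prop}
Choose a small pair $(K,L)$ adapted to $\eta$ with $\Lambda=L\cap\h\subset\h(r)$. Corollary \ref{packets}, for $G_\eta$ and $\Lambda$, gives $r'$ and $\Sigma\subset\h^*$. We may assume that $\varphi=\varphi_{Y,\Lambda}$ with $Y\in\Sigma$.

The centraliser in $G$ of a maximal torus of $G_\eta$ is a maximal torus of $G$. So every Cartan subspace of $\h^*$ lies in one of $\g^*$. By Lemma \ref{lip}, for $R$ large independently of $Y$, the map $\nu_R$ is constant on the cell $\Omega_Y$, which contains $Y+\Lambda^\perp$. Thus $E_b\varphi$ equals $\varphi$ or $0$, according as $\nu_R(Y)=b$ or not. We take $\varphi^b=E_b\varphi$. It remains to prove that
$$
\tr\tilde\pi(f_{\eta,\varphi})\ne0\ \Longrightarrow\ \nu_R(Y)=\nu_R(\pi).\eqno(1)
$$

For a cell $\Omega$ put $\Theta_\Omega(\gamma)=\tr(\pi(e_\Omega)\tilde\pi(\gamma))$. This function is locally constant and invariant under $K$-conjugation. With $u_\Omega(X)=\Theta_\Omega(\exp(X)\eta)$ we have the finite sum
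$$
\tr\tilde\pi(f_{\eta,\varphi})=\sum_\Omega J_\Omega,\qquad J_\Omega=\int_\Lambda u_\Omega(X)\psi(-\langle Y,X\rangle)\,dX.
$$
Since $e_\Omega$ is idempotent, $\Theta_\Omega(\gamma)=\int_Le_\Omega(Z)\Theta_\Omega(\exp(Z)\gamma)\,dZ$. By \ref{formula}(2), it follows that
$$
u_\Omega(X)=\int_Le_\Omega(Z)\,u_\Omega(X+\mathrm pZ)\,dZ\qquad(X\in\Lambda).
$$
Insert this in $J_\Omega$. As $\langle Y,\mathrm pZ\rangle=\langle Y,Z\rangle$, we get $J_\Omega=\hat e_\Omega(Y)J_\Omega$. Only $\Omega=\Omega_Y$ can therefore contribute, and if it does, it occurs in $\pi$. Proposition \ref{def} gives (1).\fin

\subsection{Parabolic induction and Bernstein idempotents}\label{idempotents}

\begin{prop}\label{ind}
For $R$ large the following holds. If $P=MN$ is a parabolic subgroup and $\sigma$ is an irreducible representation of $M(F)$, then every constituent $\pi$ of $\Ind_P^G\sigma$ satisfies $\nu_R(\sigma)\mapsto\nu_R(\pi)$. Each fibre of $\pi\mapsto\nu_R(\pi)$ is a finite union of Bernstein components.
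\end{prop}
There are finitely many $P$ up to conjugacy, so we fix one. Apply Proposition \ref{desc} to $M$ and $\eta=1$, obtaining $r'$. Choose a small pair for $G$ with $L\subset\g(r')$, and $\Sigma$ as in \ref{definition}(1). Take $R$ so large that $\nu_R$ is constant on $\Omega_Y$ for each $Y\in\Sigma$. Let $b$ be the image of $\nu_R(\sigma)$, let $Y\in\Sigma$ satisfy $\nu_R(Y)\neq b$, and put $\varphi=\varphi_{Y,L}$.

The trace of $\varphi$ in the induced representation is $\tr\sigma(\varphi_P)$. Here $\varphi_P\in C_c^\infty(\m(r'))$ is the constant term, obtained by averaging over a good maximal compact subgroup and integrating over $\mathfrak n$. Its Fourier transform is obtained from $\hat\varphi$ by the same averaging and by integrating over the annihilator of $\mathfrak p$. Adding an element of that annihilator to an element of $\m^*$ does not change $\nu$. Hence $E_{\nu_R(\sigma)}\varphi_P=0$, and $\tr\sigma(\varphi_P)=0$ by Proposition \ref{desc}.

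By the positivity in \ref{cells}(1), the cell $\Omega_Y$ occurs in no constituent. By \ref{definition}(1), every constituent has $\nu_R(\pi)=b$.

An unramified twist does not change which cells occur. So $\nu_R$ is constant on Bernstein components. By Lemma \ref{level}(i), a fibre consists of representations of bounded level, and these lie in finitely many components.\fin

For $b\in\N_R(G)$, let $e_b$ be the idempotent of the Bernstein centre which is $1$ exactly on the $\pi$ with $\nu_R(\pi)=b$. It acts on $C_c^\infty(\tG(F))$ by left convolution. For a virtual representation $\tilde\pi$, let $\tilde\pi[b]$ be the part formed by its constituents with $\nu_R=b$. Then $\tr\tilde\pi(e_bf)=\tr\tilde\pi[b](f)$, so $e_b$ acts on $I(\tG)$. Proposition \ref{desc} now reads
$$
e_bf_{\eta,\varphi}=f_{\eta,\varphi^b}\quad\text{in }I(\tG),\qquad \varphi^b\equiv E_b\varphi.\eqno(1)
$$
For a Levi space $\tM$, Proposition \ref{ind} gives
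$$
(\Ind_{\tM}^{\tG}\tau)[b]=\sum_{b_M\mapsto b}\Ind_{\tM}^{\tG}(\tau[b_M]).\eqno(2)
$$

By Lemma \ref{level}(ii), for $R$ large the irreducible representations on an endoscopic datum $\bG$ have $\nu_R\in\N_R(G')$. Formula (1) also holds on $\bG$, for $b'\in\N_R(G')$ and functions $\varphi$ on $\g'_\epsilon$. To see this, split $\g'_1=\mathfrak c_1\oplus\g'$ and lift $\epsilon$ to $\tG'_1(F)$. Apply (1) to $\varphi_0\otimes\varphi$, where $\varphi_0$ is the normalised characteristic function of a fixed small lattice of $\mathfrak c_1$. Since $\hat\varphi_0$ has bounded support, $E_{b'}(\varphi_0\otimes\varphi)=\varphi_0\otimes E_{b'}\varphi$ for $R$ large. Now integrate over $C_1(F)$ against the prescribed character.

\section{Infinitesimal characters and transfer}

Fix an endoscopic datum $\bG$ of $(\tG,\omega)$, not necessarily elliptic. For $b\in\N_R(G)$ put $e'_b=\sum_{b'\mapsto b}e_{b'}$ and $E'_b=\sum_{b'\mapsto b}E_{b'}$.

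\subsection{Recollections on the descent of transfer}\label{recall1}

Let $\mathcal X$ be the set of $F$-points of the variety of semisimple classes of $\tG$. Both $\tG(F)$ and $\tG'(F)$ map to $\mathcal X$. Fix $x\in\mathcal X$. Let $\eta_i\in\tG(F)$ and $\epsilon_j\in\tG'(F)$ represent the finitely many semisimple conjugacy classes above $x$. Write $SI(\h)$ for the quotient of $C_c^\infty(\h)$ by the unstable functions. We use three known facts.

\medskip
(D1) \emph{Harish-Chandra descent} \cite[I.4]{MW}. Given $r>0$, there is a neighbourhood $\mathcal U$ of $x$ such that every $f$ supported above $\mathcal U$ equals in $I(\tG)$ a sum $\sum_if_{\eta_i,\varphi_i}$, with $\varphi_i$ supported in $\g_{\eta_i}(r)$. The same holds on $\bG$, with the $\epsilon_j$.

\medskip
(D2) \emph{Descent of transfer} \cite[Chapter 3]{W2}, \cite[III.5]{MW}. Let $r$ be small, and let $\varphi_i$, $\varphi'_j$ be supported in $\g_{\eta_i}(r)$, $\g'_{\epsilon_j}(r)$. Then $\sum_jf_{\epsilon_j,\varphi'_j}$ is a transfer of $\sum_if_{\eta_i,\varphi_i}$ if and only if
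$$
\sum_it_{\eta_i,\epsilon}\,\varphi_i=\sum_jt_{\epsilon_j,\epsilon}\,\varphi'_j\quad\text{in }SI(\g'_\epsilon)\eqno(1)
$$
for every $\epsilon$ among the $\epsilon_j$ whose connected centraliser is quasi-split.

The map $t_{\eta,\epsilon}:I(\g_\eta)\to SI(\g'_\epsilon)$ is a finite linear combination, possibly empty, of \emph{elementary} maps. An elementary map is the Lie algebra transfer from $G_{\eta,SC}$ to an endoscopic group $\bar H$, followed by the non-standard transfer from $\bar H_{SC}$ to $G'_{\epsilon,SC}$, the centres being carried along. On Cartan subalgebras its correspondence is the natural isomorphism $\ft^\theta\to\ft/(1-\theta)\ft\simeq\ft'$. The map $t_{\epsilon_j,\epsilon}$ is of the same kind, for $\tG'$ and its principal datum.

\medskip
(D3) \emph{Fourier transform}. Identify each Lie algebra with its dual by invariant forms which correspond on Cartan subalgebras. Then the Fourier transform preserves unstable functions. It commutes with standard and with non-standard transfer, up to non-zero constants. See \cite{W1} and \cite[1.8]{W2}, together with the fundamental lemmas proved in \cite{N}.

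\subsection{Recollections on elliptic representations}\label{recall2}

``Elliptic'' will mean a finite linear combination of the elliptic tempered characters of \cite[2.12]{W3}. Each of these characters is supported on a single Bernstein component. So $\tau[b]$ is elliptic whenever $\tau$ is. The following facts are due to Arthur \cite{A1} in the untwisted case. For the twisted case see \cite[Section 7]{W3} and \cite[I.3 and Chapter XI]{MW}.

\medskip
(S1) An elliptic virtual representation is determined by its values on cuspidal functions. On $\bG$, it is stable if it annihilates the unstable cuspidal functions.

(S2) A function on $\bG$ is unstable if and only if it is annihilated by all $\Ind_{\tM'}^{\tG'}\tau'$, where $\tM'$ is a Levi space and $\tau'$ is stable and elliptic.

(S3) If $\tM'$ is not relevant, the distribution $\Ind_{\tM'}^{\tG'}\tau'$ annihilates all transfers, for every stable $\tau'$. Otherwise $\tM'$ comes from an elliptic datum ${\bf M}'$ of a Levi space $\tM$, and transfer commutes with induction from ${\bf M}'$ and $\tM$. In that case the transfer to $\tM$ of a stable elliptic $\tau'$ is elliptic.

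\subsection{Functions supported near a semisimple class}

\begin{lem}\label{near}
Every $x\in\mathcal X$ has a compact open neighbourhood $\mathcal U$ such that the following holds for $R$ large and all $b\in\N_R(G)$. If $f$ and $f'$ are supported above $\mathcal U$ and $f'$ is a transfer of $f$, then $e'_bf'$ is a transfer of $e_bf$.
\end{lem}
We first check that $t\,E_b=E'_b\,t$ for every elementary map $t$. By (D3), the Fourier transform changes $t$ into a multiple of the analogous map $t^*$ between the dual Lie algebras. A stable orbital integral of $t^*\Phi$ at $Y'$ is a linear combination of orbital integrals of $\Phi$ at points $Y$ corresponding to $Y'$.

This correspondence is the transpose of $\ft^\theta\to\ft'$. We have embedded $\g_\eta^*$ in $\g^*$ by extending linear forms by zero on $(1-\Ad\eta)\g$. So the composite $\ft'^*\to(\ft^\theta)^*\to\ft^*$ is the inclusion induced by $X^*(T')=X^*(T)^\theta$. Hence $\nu_R(Y')\mapsto\nu_R(Y)$. Thus $t^*$ commutes with the multipliers defining $E_b$ and $E'_b$, as claimed. In the same way $t_{\epsilon_j,\epsilon}$ commutes with each $E_{b'}$.

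Choose $r$ as in (D2). Choose $r'$ and a lower bound for $R$ such that \ref{idempotents}(1) holds at all the $\eta_i$ and $\epsilon_j$. Choose $\mathcal U$ by (D1) for the radius $r'$. Then $f$ and $f'$ are represented by functions $\varphi_i$ and $\varphi'_j$ which satisfy \ref{recall1}(1). By \ref{idempotents}(1), $e_bf$ and $e'_bf'$ are represented by functions supported within the radius $r$ and equivalent to $E_b\varphi_i$ and $E'_b\varphi'_j$. Applying $E'_b$ to \ref{recall1}(1) shows that these satisfy \ref{recall1}(1) again. We conclude by (D2).\fin

\begin{cor}\label{cusp}
For $R$ large, every cuspidal $f$ has a transfer $f'$ such that $e'_bf'$ is a transfer of $e_bf$ for all $b$. If $0$ is a transfer of $f$, we may take $f'=0$.
\end{cor}
Let $A_{\tG}$ be the maximal split torus in $Z(G)^\theta$. Translation by $a\in A_{\tG}(F)$ commutes with $e_b$. Up to a scalar, it corresponds under transfer to a central translation on $\tG'_1(F)$, and this commutes with $e'_b$. So the lemma holds for $a\mathcal U$ with the same bound on $R$ as for $\mathcal U$.

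The image in $\mathcal X$ of the elliptic maximal twisted tori is closed, and compact modulo $A_{\tG}(F)$. It is therefore covered by the translates of finitely many sets $\mathcal U$. Take $R$ large for these.

Cut $f$ by the characteristic functions of a finite partition into compact open subsets of $\mathcal X$, each contained in such a translate or disjoint from the elliptic image. Pieces of the second kind vanish in $I(\tG)$, since $f$ is cuspidal. For each remaining piece choose a transfer supported above the same set, taking $0$ when possible, and apply the lemma.\fin

\subsection{The local theorem}

\begin{thm}\label{local}
There is $R_0$, depending only on $\tG$, $\omega$, $\psi$, $\bG$ and the auxiliary data, such that for $R\ge R_0$:

(i) if $f'$ is an unstable function on $\bG$, so is $e_{b'}f'$ for every $b'\in\N_R(G')$;

(ii) if $f'$ is a transfer of $f$, then $\sum_{b'\mapsto b}e_{b'}f'$ is a transfer of $e_bf$ for every $b\in\N_R(G)$.

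\noindent Consequently, if $\pi'$ is a stable virtual representation on $\bG$, each $\pi'[b']$ is stable, and every constituent of its transfer has for infinitesimal character the image of $b'$.
\end{thm}
There are finitely many Levi spaces up to conjugacy. We take $R$ large for all of them.

Let $\tau'$ be a stable elliptic virtual representation of a Levi space $\tM'_1$ of $\tG'_1$. Apply Corollary \ref{cusp} to $\tM'_1$ and its principal datum, for which having transfer $0$ means being unstable. It shows that the idempotents of $M'_1$ send unstable cuspidal functions to unstable functions. So each $\tau'[b'_M]$ annihilates the unstable cuspidal functions. It is elliptic, hence stable by (S1). By \ref{idempotents}(2), $(\Ind\tau')[b']$ is then stable. If $f'$ is unstable, we get
$$
\tr(\Ind\tau')(e_{b'}f')=\tr(\Ind\tau')[b'](f')=0,
$$
and (S2) gives (i).

Suppose next that $\tM'$ is relevant, with corresponding Levi space $\tM$. For $b_M\in\N_R(M)$ we claim that
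$$
(\trans\tau')[b_M]=\sum_{b'_M\mapsto b_M}\trans(\tau'[b'_M]).\eqno(1)
$$
The right side is defined by the preceding paragraph. Both sides are elliptic by (S3). They agree on cuspidal functions by Corollary \ref{cusp} for $\tM$ and ${\bf M}'$. So (1) follows from (S1).

Put $\pi'=\Ind\tau'$. Inducing (1) and using \ref{idempotents}(2) and (S3), we obtain
$$
(\trans\pi')[b]=\sum_{b'\mapsto b}\trans(\pi'[b']).\eqno(2)
$$
This also holds when $\tM'$ is not relevant, since both sides then vanish by (S3).

Let $f'$ be a transfer of $f$ and $f''$ a transfer of $e_bf$. Evaluating (2) at $f$ gives $\tr\pi'(f'')=\tr\pi'(e'_bf')$. As this holds for all such $\pi'$, the difference $f''-e'_bf'$ is unstable by (S2). This is (ii). The last assertion follows from (i) and (ii) by duality and the linear independence of characters.\fin

The constant $R_0$ produced by this proof is not explicit.

\section{Stabilisation of the trace formula}\label{stab}

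\subsection{Recollections}\label{recall3}

Let $k$, $\tG$, $\omega$ and $V\supset V_{ram}$ be as in the introduction. Let $\bG$ run over the finitely many classes of relevant elliptic endoscopic data unramified outside $V$, with fixed auxiliary data.

We denote by $\pi_{disc}(\nu_\infty,c^V)$ the part with parameters $\nu_\infty$, $c^V$ of the discrete part of the trace formula \cite[5.1]{X}. Its stable analogue on $\bG$ \cite[5.6]{X} is denoted by $\pi^{\bG}_{st}(\nu'_\infty,c'^V)$. We view them as distributions on test functions at the places of $V$ which are $K$-finite at infinity. We use two results of \cite{X}.

\medskip
(G1) \cite[5.3, 5.6]{X}. Fix the archimedean infinitesimal character and a finite set of $K$-types at the places of $V$. Then only finitely many constituents of these virtual representations contain one of those $K$-types, even when the Satake parameters vary. The distributions $\pi_{st}^{\bG}(\nu'_\infty,c'^V)$ are stable.

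(G2) \cite[8.1]{X}, with its hypotheses supplied by \cite{LMW,HD}. The identity (1) of the introduction holds.

\subsection{Spectral stabilisation in finite length}

At each finite $v\in V$ fix an additive character, and a radius $R_v$ for which Theorem \ref{local} holds for the localisations of all the $\bG$. A \emph{$V$-infinitesimal character} of $G$ is a family $\nu_V=(\nu_\infty,(b_v))$, with $b_v\in\N_{R_v}(G_v)$ for each finite $v\in V$.

Let $\pi_{disc}(\nu_V,c^V)$ be the part of $\pi_{disc}(\nu_\infty,c^V)$ formed by the constituents with $\nu_{R_v}(\pi_v)=b_v$ for all these $v$. Define $\pi^{\bG}_{st}(\nu'_V,c'^V)$ in the same way. The relation $\nu'_V\mapsto\nu_V$ is defined place by place.

\begin{thm}\label{global}
Let $\nu_V$ be a $V$-infinitesimal character of $G$.

(i) The virtual representations $\pi_{disc}(\nu_V,c^V)$ and $\pi_{st}^{\bG}(\nu'_V,c'^V)$, for $\nu'_V\mapsto\nu_V$, have finite length. Only finitely many of them are non-zero as $c^V$, $\bG$, $\nu'_V$ and $c'^V$ vary.

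(ii) Each $\pi_{st}^{\bG}(\nu'_V,c'^V)$ is stable.

(iii) For every $c^V$,
$$
\pi_{disc}(\nu_V,c^V)=\sum_{\bG}i(\tG,\bG)\sum_{\nu'_V\mapsto\nu_V,\ c'^V\mapsto c^V}\trans\,\pi^{\bG}_{st}(\nu'_V,c'^V).
$$
\end{thm}
For each $\bG$, only finitely many $\nu'_V$ map to $\nu_V$. An archimedean infinitesimal character belongs to finitely many irreducible Harish-Chandra modules. At a finite place, Lemma \ref{level}(i) bounds the level in terms of $b_v$ or $b'_v$. So all the constituents in question contain one of a fixed finite set of $K$-types, and (i) follows from (G1).

Put $e_{\nu_V}=\bigotimes_ve_{b_v}$, and define $e_{\nu'_V}$ likewise. For a test function $f'_V$ on $\bG$,
$$
\tr\pi^{\bG}_{st}(\nu'_V,c'^V)(f'_V)=\tr\pi^{\bG}_{st}(\nu'_\infty,c'^V)(e_{\nu'_V}f'_V).\eqno(1)
$$
If a pure tensor $f'_V$ is unstable at one place, so is $e_{\nu'_V}f'_V$, by Theorem \ref{local}(i). With (G1) this proves (ii).

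Finally, evaluate (G2) at $e_{\nu_V}f_V$. The left side becomes $\tr\pi_{disc}(\nu_V,c^V)(f_V)$. By Theorem \ref{local}(ii), a transfer of $e_{\nu_V}f_V$ to $\bG$ is
$$
\sum_{(b'_v)\mapsto(b_v)}\Bigl(\bigotimes_ve_{b'_v}\Bigr)f_V^{\bG}.
$$
By (1), the right side becomes the right side of (iii), evaluated at $f_V$.\fin

The same substitution refines the identity of \cite[8.2]{X}, in which a character of $G/Z(G)^\theta$ is also fixed.

\subsection{A remark on ramification and on finiteness}\label{finite}

\begin{cor}
There is a constant $C$, depending only on the data fixed above, with the following property. Every constituent $\tilde\pi$ of $\pi_{disc}(\nu_\infty,c^V)$ occurs in the transfer of some $\pi_{st}^{\bG}(\nu'_V,c'^V)$, with $\nu'_\infty\mapsto\nu_\infty$ and $c'^V\mapsto c^V$, all of whose constituents $\pi'$ satisfy $|n(\pi'_v)-n(\pi_v)|\le C$ at every finite $v\in V$.
\end{cor}
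Apply Theorem \ref{global}(iii) to the $V$-infinitesimal character of $\tilde\pi$. The inclusions $X^*(T'_1)\supset X^*(T')\subset X^*(T)$ are saturated, so they preserve the norms. We conclude by Lemma \ref{level}(i).\fin

By Theorem \ref{global}(i), the sum $\sum_{\nu_\infty}\pi_{disc}(\nu_\infty,c^V)$ has finite length if and only if $\pi_{disc}(\nu_V,c^V)$ vanishes for all but finitely many $\nu_V$. The question of \cite[8.4]{X} thus takes the same form at finite and infinite places: does $c^V$ determine $\nu_V$ up to finitely many possibilities? We have no proof of this for a general group.

\section{Proof of \ref{reduction}}\label{proofkey}

We prove Proposition \ref{key} by induction on $\dim H_{SC}$. There is nothing to prove for a torus. A $\Gamma$-invariant function is a sum of tensor products of functions on the duals of the centre and of the derived algebra, each invariant under a fixed lattice. So we may assume that $H$ is semisimple and simply connected. We identify $\h^*$ with $\h$ by the Killing form.

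Choose $r$ with $\Gamma^\perp\subset\mathfrak u:=\h(r)$, and a lattice $\Lambda\supset\Gamma^\perp$ meeting every orbit in $\mathfrak u$. Use the norm with unit ball $\Lambda$. Put $\mathcal S=\Lambda\setminus\varpi\Lambda$, and write $D(N,\varepsilon)$ for the closed ball with centre $N$ and radius $\varepsilon$. Let $\mathcal A$ be the space of test functions supported in $\mathfrak u\cap\Lambda$. The function $\Phi$ of the proposition is $\hat\varphi$ for some $\varphi\in\mathcal A$.

\subsection{Frequencies near the nilpotent cone}\label{nilp}

\begin{lem}
Let $N\in\mathcal S$ be nilpotent. There are $\varepsilon\in(0,1)$ and $m_0$ with the following property. If $m\ge m_0$, $\varphi\in\mathcal A$, and $\hat\varphi$ is supported in $\varpi^{-m}D(N,\varepsilon)$, then $\varphi$ is equivalent to some $\varphi'\in\mathcal A$ with $\hat\varphi'$ supported in $\{|Y|<q^m\}$.
\end{lem}
Below, the constants $c$ and $C_i$ depend only on $N$, $\mathfrak u$ and $\Lambda$. The integer $m$ is large in terms of $\varepsilon$.

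Put $n=\lceil m/2\rceil+c$, and let $\varphi^\natural$ be the average of $\varphi\circ e^{\ad U}$ over $U\in\varpi^n\Lambda$. Then $\varphi^\natural\equiv\varphi$ and $\varphi^\natural\in\mathcal A$. Its Fourier transform is still supported in $\varpi^{-m}D(N,\varepsilon)$.

The function $\varphi$ is invariant under translation by $\varpi^m\Lambda^\perp$. So for $c$ large enough, $\varphi(e^{\ad U}X)=\varphi(X+[U,X])$ for all $X\in\Lambda$. By Fourier inversion,
$$
\varphi^\natural(X)=\int_{[X,Y]\in(\varpi^n\Lambda)^\perp}\hat\varphi(Y)\psi(-\langle Y,X\rangle)\,dY\qquad(X\in\Lambda).
$$
If $\varphi^\natural(X)\neq0$, there is thus $Y\in\varpi^{-m}D(N,\varepsilon)$ with $|[X,Y]|\le C_1q^n$. It follows that $|[X,N]|\le C_2\varepsilon$. Hence $X$ is within $C_3\varepsilon$ of the centraliser $\h_N$. We assume $C_3\varepsilon\le1$.

By the Jacobson--Morozov theorem there is a cocharacter $\lambda$ with $\Ad\lambda(s)N=s^2N$, whose weights on $\h_N$ are non-negative. There is therefore a lattice $\Lambda_2$ containing $\Ad\lambda(s)(\h_N\cap\Lambda)$ for \emph{all} $|s|\le1$. The set $\Lambda_2\cap\mathfrak u$ is compact. Write it as a finite disjoint union of compact open sets $U_j$ with $\Ad(h_j)U_j\subset\Lambda$, where $h_j\in H(F)$. These choices do not depend on $s$ or $\varepsilon$.

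Given $s$, take $\varepsilon$ so small that $\Ad\lambda(s)$ maps $D(0,C_3\varepsilon)$ into $\Lambda_2$ and $D(0,\varepsilon)$ into $D(0,|s|^2)$. Then $\varphi_1=\varphi^\natural\circ\Ad\lambda(s)^{-1}$ is supported in $\Lambda_2\cap\mathfrak u$, and $\hat\varphi_1$ is supported in $\{|Y|\le|s|^2q^m\}$. Put
$$
\varphi'=\sum_j(1_{U_j}\varphi_1)\circ\Ad(h_j)^{-1}.
$$
This function lies in $\mathcal A$ and is equivalent to $\varphi$. Its Fourier transform is supported in $\{|Y|\le C_4\max(|s|^2q^m,C_5)\}$. It suffices to choose first $s$ with $C_4|s|^2<1$, then $\varepsilon$, and then $m_0$.\fin

Cover the nilpotent elements of $\mathcal S$ by finitely many of these balls $D(N,\varepsilon)$. We may take them disjoint, since the norm is ultrametric. Let $\mathcal V$ be their union, and let $\Lambda_3$ be a lattice whose translations preserve $\mathfrak u\cap\Lambda$.

For large $m$, the sets $\varpi^{-m}D(N,\varepsilon)$ and $\varpi^{-m}(\mathcal S\setminus\mathcal V)$ are $\Lambda_3^\perp$-invariant. Cutting $\hat\varphi$ by one of them convolves $\varphi$ with a function supported in $\Lambda_3$, and so preserves $\mathcal A$.

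Apply the lemma to the outermost shell $\varpi^{-m}\mathcal S$ which meets the support of $\hat\varphi$. Set aside the part of $\hat\varphi$ lying in $\varpi^{-m}(\mathcal S\setminus\mathcal V)$, and continue with what remains. Descending induction on $m$ gives an integer $m_1$, independent of $\varphi$, such that $\Phi$ is equivalent to a $\Lambda^\perp$-invariant function supported in
$$
D(0,q^{m_1})\ \cup\bigcup_{m>m_1}\varpi^{-m}(\mathcal S\setminus\mathcal V).\eqno(1)
$$

\subsection{Frequencies near a semisimple direction}\label{ss}

\begin{lem}
Every non-zero semisimple $S\in\h$ has a compact open neighbourhood $\mathcal W$ with the following property. For every lattice $\Gamma_0$ there are a lattice $\Gamma'$ and an almost semisimple set $\Sigma$ such that, for all $m\ge0$, every $\Gamma_0$-invariant function $\Phi$ supported in $\varpi^{-m}\mathcal W$ is equivalent to a $\Gamma'$-invariant function supported in $\Sigma$.
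\end{lem}
Bounded sets are almost semisimple, so only large $m$ matter. Let $M$ be the centraliser of $S$ and put $\q=[S,\h]$. Then $\dim M_{SC}<\dim H$.

Choose a lattice $\q_0\subset\q$ and a ball $\mathcal W^+\subset\m$ about $S$, both small. Then $\alpha(U,Z)=e^{\ad U}Z$ is a bi-Lipschitz bijection of $\q_0\times\mathcal W^+$ onto a compact open set, and its Jacobian has constant absolute value. For $\Phi$ supported in $\varpi^{-m}\alpha(\q_0\times\mathcal W^+)$, put
$$
\Phi_M(Z)=1_{\varpi^{-m}\mathcal W^+}(Z)\int_{\q_0}\Phi(e^{\ad U}Z)\,dU.
$$
By Harish-Chandra descent \cite{HC}, for given $m$ the class of $\Phi_M$ in $I(\m)$ determines that of $\Phi$ in $I(\h)$.

Let $\ft^M_j$ be the fixed Cartan subalgebras of $\m$, and let $\nu^M$ be the Chevalley map of $M$. As $S$ is central in $\m$, the quantity $d(\nu^M(S'),\nu^M(S))$, for $S'\in\ft_j^M$, is a norm of $S'-S$. Let $\kappa$ be the characteristic function of the set
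$$
\{Z\in\m:\ d(\nu^M(Z),\nu^M(S))\le\delta\}.
$$
We choose $\delta$ so small that this set meets each $\ft^M_j$ inside $\mathcal W^+$. Let $\mathcal W_0\subset\mathcal W^+$ be a ball about $S$ on which $\kappa=1$, and put $\mathcal W=\alpha(\q_0\times\mathcal W_0)$. None of this depends on $\Gamma_0$.

Let $\Phi$ be as in the statement. For large $m$, the function $\Phi_M$ is supported in $\varpi^{-m}\mathcal W_0$ and is invariant under a lattice independent of $m$. By the induction hypothesis it is equivalent to a function $\Psi_0$ which is invariant under a lattice $\Gamma_1$ and supported within a distance $C$ of $\bigcup\ft_j^M$. Here $\Gamma_1$ and $C$ are independent of $m$ and $\Phi$.

Put $\Psi(Z)=\kappa(\varpi^mZ)\Psi_0(Z)$. The cut-off is invariant and equals $1$ on the support of $\Phi_M$, so $\Psi\equiv\Phi_M$. By Lemma \ref{lip}, for large $m$ we have $\kappa(\varpi^m(S'+E))=\kappa(\varpi^mS')$ whenever $S'\in\ft_j^M$ and $E$ lies in a fixed bounded set. Hence $\Psi$ is $\Gamma_1$-invariant and supported in $\varpi^{-m}\mathcal W^+$.

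For $(U,Z)\in\q_0\times\varpi^{-m}\mathcal W^+$ define
$$
\Phi'(e^{\ad U}Z)=\vol(\varpi^m\q_0)^{-1}\,1_{\varpi^m\q_0}(U)\,\Psi(Z),
$$
and extend $\Phi'$ by zero. Then $\Phi'_M=\Psi$, so $\Phi'\equiv\Phi$.

On the support of $\Phi'$ we have $|U|=O(q^{-m})$ and $|Z|=O(q^m)$. So $e^{\ad U}Z-Z$ is bounded, and this support lies at bounded distance from $\bigcup\ft_j^M$. Since $\alpha$ is bi-Lipschitz, moving $e^{\ad U}Z$ by a vector of norm $\rho$ moves $U$ by $O(q^{-m}\rho)$ and $Z$ by $O(\rho)$. So $\Phi'$ is invariant under a lattice independent of $m$.

Finally, split $\Phi'$ along the cosets of that lattice. Conjugate each piece by one of finitely many elements of $H(F)$ which carry the $\ft_j^M$ to the fixed Cartan subalgebras of $\h$. This gives the function required.\fin

\subsection{End of the proof}

An element of the compact set $\mathcal S\setminus\mathcal V$ has a non-zero semisimple part $S$, and $S$ lies in the closure of its $H(F)$-orbit. So $\mathcal S\setminus\mathcal V$ is a finite disjoint union of compact open sets, each carried by some $h\in H(F)$ into one of the neighbourhoods $\mathcal W$ of \ref{ss}.

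Enlarge $m_1$ so that the dilates of these sets by $\varpi^{-m}$ are $\Lambda^\perp$-invariant for $m>m_1$. A $\Lambda^\perp$-invariant function supported in \ref{nilp}(1) then splits into $\Lambda^\perp$-invariant pieces. One piece is supported in a fixed ball, which is almost semisimple. To each of the others, after conjugation by the relevant $h$, we apply the lemma of \ref{ss} with $\Gamma_0=\Ad(h)\Lambda^\perp$. Only finitely many pairs $(\Gamma',\Sigma)$ arise. The intersection of these lattices and the union of these sets satisfy Proposition \ref{key}.\fin

\begin{thebibliography}{LMW}
\bibitem[A1]{A1} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996), 501--579.
\bibitem[A2]{A2} J. Arthur, \emph{A stable trace formula III}, Ann. of Math. 158 (2003).
\bibitem[Ar]{Ar} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).
\bibitem[BC]{BC} S. Bhattacharya, T.-H. Chen, \emph{A description of the depth-$r$ Bernstein center for rational depths}, arXiv:2510.07845.
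\bibitem[BKV]{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).
\bibitem[BL]{BL} S. Bhattacharya, S. Li, \emph{Stability of certain elements in the Bernstein center}, arXiv:2610.33327.
\bibitem[BS]{BS} M. Boyarchenko, M. Sabitova, \emph{The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem}, Israel J. Math. 165 (2008).
\bibitem[GV]{GV} R. Ganapathy, S. Varma, \emph{On the local Langlands correspondence for split classical groups over local function fields}, J. Inst. Math. Jussieu 16 (2017).
\bibitem[Hai]{Hai} T. Haines, \emph{The stable Bernstein center and test functions for Shimura varieties}, in Automorphic forms and Galois representations, vol. 2, Cambridge Univ. Press, 2014.
\bibitem[Han]{Han} D. Hansen, \emph{Excursion operators and the stable Bernstein center}, preprint, 2026.
\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S. DeBacker and P. Sally, Amer. Math. Soc., 1999.
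\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[Ho1]{Ho1} R. Howe, \emph{The Fourier transform and germs of characters}, Math. Ann. 208 (1974).
\bibitem[Ho2]{Ho2} R. Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. 73 (1977).
\bibitem[KM]{KM} J.-L. Kim, F. Murnaghan, \emph{Character expansions and unrefined minimal K-types}, Amer. J. Math. 125 (2003).
\bibitem[Li]{Li} S. Li, \emph{Base change fundamental lemma for Bernstein centers of principal series blocks}, arXiv:2602.12336.
\bibitem[LM]{LM} B. Lemaire, M. Mishra, \emph{Matching of orbital integrals (transfer) and Roche Hecke algebra isomorphisms}, arXiv:1711.01098.
\bibitem[LMW]{LMW} B. Lemaire, C. Moeglin, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es}, arXiv:1506.03383.
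\bibitem[MW]{MW} C. Moeglin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progress in Math. 316--317, Birkh\"auser, 2016.
\bibitem[N]{N} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[O]{O} M. Oi, \emph{Depth preserving property of the local Langlands correspondence for quasi-split classical groups in a large residual characteristic}, arXiv:1804.10901.
\bibitem[W1]{W1} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
\bibitem[W2]{W2} J.-L. Waldspurger, \emph{L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. 908 (2008).
\bibitem[W3]{W3} J.-L. Waldspurger, \emph{La formule des traces locale tordue}, Mem. Amer. Math. Soc. 1198 (2018).
\bibitem[X]{X} C. Moeglin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue X: stabilisation spectrale}, arXiv, December 2014; Chapter X of \cite{MW}.
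\end{thebibliography}

\end{document}
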